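\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Cas}{\operatorname{Cas}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\title[Einstein metrics on homogeneous sphere bundles]{\textbf{Isoparametric foliation and Einstein metrics on homogeneous sphere bundles}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
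Let $H$ be a closed subgroup of a compact semisimple Lie group $G$, and let $W$ be an irreducible representation of $H$ with finite kernel. Under a mild nondegeneracy condition, we prove that the sphere bundle $G\times_H S(W\otimes\RR^k)$ carries an Einstein metric of positive scalar curvature for all large $k$. Nothing is assumed about the orbits of $H$ in the fibre, and the metrics are not locally homogeneous if $H$ has rank at least two. This gives Einstein metrics on focal submanifolds $M_2$ of OT-FKM type. When the base is a point, it extends Jensen's construction on $S^{4k-1}$ from $Sp(1)$ to all compact semisimple groups.
\end{abstract}

\maketitle

\section{\textbf{Introduction}}

In the hierarchy of A.~Gray \cite{Gra}, the Einstein metrics are followed by those with parallel Ricci tensor, and these by the class $\mathcal A$ defined by $(\nabla_X\Ric)(X,X)=0$. Isoparametric theory supplies many examples at the end of this list and almost none at its beginning. Tang and Yan \cite{TY} showed that, in all families classified at the time, the focal submanifolds of isoparametric hypersurfaces with four principal curvatures belong to $\mathcal A$. They thereby obtained simply connected solutions of Problem 16.56(i) of Besse \cite{Bes}. On the other hand, only two of these submanifolds are Einstein in the induced metric \cite{QTY}. So one is led to ask: \emph{do they carry some other metric which is Einstein?} We take up this question for the focal submanifold that fibres over the Clifford sphere. The answer comes from a general existence theorem for sphere bundles.

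Let us recall the manifolds concerned. A family of OT-FKM type \cite{FKM} is given by symmetric matrices $P_0,\dots,P_m$ on $\RR^{2l}$ with $P_iP_j+P_jP_i=2\delta_{ij}I$. Here $l=k\delta(m)$, where $\delta(m)$ is the dimension of an irreducible module of the Clifford algebra $\mathcal C_{m-1}$. For $m\equiv0 \pmod 4$ the family is called \emph{definite} if $P_0\cdots P_m=\pm I$. The focal submanifold $M_2$ consists of the unit vectors fixed by some $\sum a_iP_i$ with $\sum a_i^2=1$. The products $P_iP_j$ generate an action of $Spin(m+1)$, and
\begin{equation}\label{M2}
M_2=Spin(m+1)\times_{Spin(m)}S^{l-1}.
\end{equation}
For $m\ge5$ and $k\geq 2$, the structure group has orbits of different dimensions in the fibre.

This last feature puts $M_2$ outside the classical constructions on bundles. Jensen \cite{Jen} found a second Einstein metric on $S^{4k-1}$ by shrinking the Hopf fibres. Wang and Ziller \cite{WZ} and M.~Wang \cite{WaM} obtained Einstein metrics on sphere bundles with structure group $U(1)$ or $Sp(1)$ acting freely on the fibre. These are the closest predecessors of our result, and in all of them the Einstein equation is algebraic. Further positive Einstein metrics on spheres, sphere bundles and projective spaces come from ordinary differential equations \cite{Boh,HSY,NW,WaS,CR} or from K\"ahler geometry \cite{BGK}. Recently, gluing and toric methods have produced infinitely many topological types in dimension four \cite{Ozu,LS,CS}.

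Our main result allows an arbitrary compact structure group. We write $S(V)$ for the unit sphere of $V$ and $\Delta_L$ for the Lichnerowicz Laplacian.

\begin{thm}\label{main}
Let $(N,g_N)$ be a closed connected manifold with $\Ric=g_N$, on which a product $G\times H$ of compact Lie groups acts isometrically, with $G$ transitive and $\dim H>0$. Let $W$ be an irreducible orthogonal representation of $H$ with finite kernel, such that $H$ acts freely on $N\times(W\setminus\{0\})$. Suppose that, on the finite-dimensional space of $G$-invariant symmetric $2$-tensors of $N$,
\begin{itemize}
\item[(a)] $\Delta_L\ge0$, and $H$ acts trivially on the kernel of $\Delta_L$;
\item[(b)] no nonzero $H$-invariant tensor satisfies $\Delta_Lh=2h$.
\end{itemize}
Then, for all sufficiently large $k$, the manifold
$$M=\big(N\times S(W\otimes\RR^k)\big)/H$$
admits a $G\times O(k)$-invariant Einstein metric of positive scalar curvature.
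\end{thm}

If $d=\dim W$, the orbit space of $G\times O(k)$ has dimension at least $\frac12d(d+1)-1-\dim H$. So in general the equation to be solved is a system of partial differential equations in many variables. Taking $N=G$, we obtain the following.

\begin{thm}\label{bundles}
Let $G$ be a compact connected semisimple Lie group, and $H$ a closed subgroup of positive dimension which fixes no nonzero vector in any ideal $\mathfrak{su}(p)$, $p\ge3$, of $\mathfrak g$. Let $W$ be an irreducible orthogonal representation of $H$ with finite kernel. Then $G\times_HS(W\otimes\RR^k)$ admits a $G\times O(k)$-invariant Einstein metric of positive scalar curvature for all large $k$.

In particular, for $H=G$, every such $W$ gives a non-round $G\times O(k)$-invariant Einstein metric on the sphere $S(W\otimes\RR^k)$ for all large $k$.
\end{thm}

\begin{thm}\label{focal}
For every $m\ge5$ there is $k_0$ with the following property. If $k\ge k_0$, and the family is definite in case $m\equiv0\pmod4$, then the focal submanifold $M_2$ of OT-FKM type with $l=k\delta(m)$ admits an Einstein metric of positive scalar curvature which is not locally homogeneous.
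\end{thm}

The assertions on roundness and homogeneity come from the next proposition.

\begin{prop}\label{inhom}
Normalize the metrics constructed in Theorem \ref{main} to have Einstein constant $1$, and let $k$ be large. Then their maximal sectional curvature is bounded below by a positive constant independent of $k$. If $\operatorname{rank}H\ge2$, they are not locally homogeneous.
\end{prop}

\begin{rem}
By \cite{WaQ}, the vector bundle underlying $M_2$ in Theorem \ref{focal} represents $k$ times a generator of $\widetilde{KO}(S^m)$. It is therefore nontrivial if $m\equiv0\pmod4$, and also if $m\equiv1,2\pmod 8$ and $k$ is odd. In the other cases we get an inhomogeneous Einstein metric on $S^m\times S^{l-1}$. We do not estimate $k_0$. Irreducibility of $W$ is used in an essential way, so the indefinite families with $m\equiv0\pmod 4$ are not covered.
\end{rem}

The proof starts from the Einstein product of $N$ with a sphere of radius about $\sqrt{dk}$. Its quotient by $H$, a deformation in the sense of Cheeger \cite{Che}, is nearly Einstein where the $H$-orbits are long. Near the short orbits the error is of order one, but there the Laplacian has a strong drift which makes up for it. In Section 2 we write the problem as a perturbed Ricci--DeTurck equation \cite{DeT} on the product. In Section 3 we solve it up to any power of $1/k$. In Section 4 we invert the linearized equation with a loss of only a fixed power of $k$, and pass to an exact solution. Section 5 contains the examples. The use of the inverse dimension as a small parameter is familiar from general relativity \cite{EST}, and the semigroup in Section 3 is a variant of Mehler's formula.

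\section{\textbf{The Einstein equation on the quotient}}

We keep the assumptions of Theorem \ref{main} and put
$$d=\dim W,\qquad R=\sqrt{dk-2}.$$
Regard $W\otimes\RR^j$ as the space of $d\times j$ matrices $x$, and let $S_j$ be its sphere of radius $R$. Give $Z_j=N\times S_j$ the product metric $g_0=g_N+g_S$, with connection $\nabla$. The inclusions $Z_j\subset Z_{j+1}$ are totally geodesic. The manifold $Z=Z_k$ satisfies $\Ric=g_0$, and $n=\dim Z$ is comparable to $R^2$.

\emph{Invariant} means invariant under $G\times H\times O(j)$. Unless otherwise stated, norms, traces and integrals refer to $g_0$, and the volume of $Z$ is normalized to $1$. We write $|T|$ for the Euclidean norm of a tensor and $\|T\|$ for its supremum on unit vectors. The letters $C,c$ denote positive constants independent of $k$, and $k$ is always large.

Let $\Delta=\tr\nabla^2$, and let $\cK$ be the action of the curvature of $Z$ on symmetric $2$-tensors, with $\cK g_0=\Ric$. Then
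\begin{equation}\label{K}
\cK u=\cK_Nu+R^{-2}\big((\tr_Su)\,g_S-u_S\big),
\end{equation}
where $u_S$ is the part of $u$ with both arguments tangent to the sphere. In particular $|\cK u|\le C|u|$. Put $L=-\Delta-2\cK=\Delta_L-2$.

Let $g$ be an invariant metric on $Z$ and $\check g$ the quotient metric under $\pi:Z\to M$. Choose a basis $\xi_\alpha$ of $\mathfrak h$, viewed as vector fields, and set $Q_{\alpha\beta}=g(\xi_\alpha,\xi_\beta)$ and $\varphi=\frac12\log\det Q$. The horizontal projection is $\cH=1-\sum Q^{\alpha\beta}g(\xi_\alpha,\cdot)\xi_\beta$. Define
\begin{equation}\label{Omega}
\Omega(g)(X,Y)=\sum_{\alpha,\beta}Q^{\alpha\beta}\,g\big((1+\cH)\nabla^g_{\cH X}\xi_\alpha,\ \nabla^g_{\cH Y}\xi_\beta\big).
\end{equation}
This does not depend on the basis. In terms of O'Neill's tensors it equals $2(A_X,A_Y)+(TX,TY)$ on horizontal vectors. The mean curvature vector of the orbits is $-\operatorname{grad}\varphi$, so \cite[(9.36c)]{Bes} reads
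\begin{equation}\label{ONeill}
\Ric(\check g)=\Ric(g)+\Omega(g)+\operatorname{Hess}_{\check g}\varphi\qquad\text{on horizontal vectors.}
\end{equation}
Let $V^c=g^{ab}(\Gamma(g)-\Gamma(g_0))^c_{ab}$ be the DeTurck field, and put
$$\cF(g)=2\Ric(g)-\mathrm{Lie}_Vg-2g+2\Omega(g).$$
Since $V$ is $H$-invariant, \eqref{ONeill} gives the following.

\begin{lem}\label{soliton}
If $\cF(g)=0$, then $\Ric(\check g)-\check g=\frac12\mathrm{Lie}_Y\check g$ with $Y=\pi_*V+\operatorname{grad}\varphi$.
\end{lem}

By the standard formula for the Ricci--DeTurck operator \cite[Lemma 2.1]{Shi},
\begin{equation}\label{F}
\cF(g)=-g^{ab}\nabla_a\nabla_bg+g\circ\cK(g^{-1})+\cK(g^{-1})\circ g-2g+\mathcal Q(g)+2\Omega(g).
\end{equation}
Here $\mathcal Q$ is a universal linear combination of contractions of $g^{ab}g^{pq}\,\nabla g\otimes\nabla g$, in which each factor $\nabla g$ carries one of $a,b$, one of $p,q$, and one free index. Thus $\cF(g_0)=2\Omega(g_0)$, and the linearization of $\cF-2\Omega$ at $g_0$ is $L$.

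\section{\textbf{Approximate solutions}}

\subsection{Stable tensors}

We keep $R$ fixed and let the number $j$ of columns vary. A \emph{stable tensor} is a sequence of smooth $G\times O(j)$-invariant covariant tensor fields on the $Z_j$, each of which restricts to the preceding one. Its norm $\|T\|$ at a point of $Z_j$ is the supremum on unit vectors tangent to any $Z_{j'}$ with $j'\ge j$. At such a point we call the columns after the $j$-th \emph{new}. Reflection in a new column fixes the point, whence the parity rule:
\begin{itemize}
\item[(P)] a component of a stable tensor vanishes if some new column occurs in an odd number of its arguments.
\end{itemize}

Covariant derivatives of stable tensors are stable. By (P), the contraction of one index of $T$ with one index of another factor $T'$ is stable, and its norm is at most $\|T\|\,\|T'\|$.

A contraction of two indices of the same tensor will be called \emph{closed}. It depends on $j$. Let $\tr_\perp T$ be the trace over the $d$ directions of one new column. On $Z_j$ we have $\tr_{Z_{j+1}}T=\tr_{Z_j}T+\tr_\perp T$. Hence $\tr_\perp T$ and $\tr_0T=\tr_{Z_j}T-j\tr_\perp T$ are stable, both operations commute with $\nabla$, and
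\begin{equation}\label{trace}
\tr_ZT=\tr_0T+k\tr_\perp T .
\end{equation}
A point and $q$ tangent vectors can be rotated into the first $d(q+1)$ columns. Therefore
$$\|\tr_0T\|+\|\tr_\perp T\|\le C\|T\|.$$
Each term of \eqref{F} can be formed with at most one closed contraction. Replacing it by the right side of \eqref{trace}, we let $\cF$ and $L$ act on invariant stable tensors. On $Z$ they agree with the original operators.

Split $\nabla=\nabla^N+\nabla^S$ according to the direction of differentiation. The $G$-invariant tensors of a given rank on $N$ form a finite-dimensional space. So on stable tensors $\nabla^N$ is a bounded algebraic operation commuting with $\nabla^S$. Moreover, invariant functions on $N$ are constant, which gives:
\begin{itemize}
\item[(C)] $\nabla^N$ annihilates the part of a stable tensor whose arguments are all tangent to the sphere.
\end{itemize}

Our weight is
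$$r=\big(1+\lambda_{\min}(xx^t)\big)^{1/2},\qquad 1\le r\le CR.$$
Let $\cT^a$ be the class of families of stable tensors, indexed by large $k$, such that
$$\|(\nabla^S)^iT\|\le C_i\,r^{-a-i}\qquad(i\ge0)$$
with $C_i$ independent of $k$. Products and non-closed contractions map $\cT^a\times\cT^{a'}$ to $\cT^{a+a'}$. The operations $\nabla^N,\tr_0,\tr_\perp$ preserve $\cT^a$, and $\nabla^S\cT^a\subset\cT^{a+1}$. For $a\le a'$ we have $\cT^{a'}\subset\cT^a\subset R^{a'-a}\cT^{a'}$. If $h\in R^{-3/2}\cT^0$, the Neumann series shows that $(g_0+h)^{-1}-g_0^{-1}\in R^{-3/2}\cT^0$.

\begin{lem}\label{lemOmega}
Let $g=g_0+h$ with $h\in R^{-3/2}\cT^0$ invariant. Then $\Omega(g)\in\cT^2$, and $D\Omega_g(u)\in\cT^1$ for $u\in\cT^0$. For any symmetric $2$-tensor $u$ on $Z$,
\begin{equation}\label{DOmega}
|D\Omega_g(u)|\le C\big(r^{-1}|\nabla u|+Rr^{-2}|u|\big).
\end{equation}
Moreover $|d\varphi|+\|A\|\le C/r$, and this needs only $\|h\|+\|\nabla h\|\le CR^{-3/2}$.
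\end{lem}

\begin{proof}
Fix a norm on $\mathfrak h$. For $\xi\in\mathfrak h$ we have
$$g_0(\xi,\xi)=g_N(\xi,\xi)+\tr(\xi xx^t\xi^t).$$
This is at least $c|\xi|^2$, by freeness and compactness of the set of matrices $xx^t/R^2$. It is also at least $c\lambda_{\min}(xx^t)|\xi|^2$, because $W$ has finite kernel. Thus $g_0(\xi,\xi)\ge cr^2|\xi|^2$.

Fix a point $z$ and choose the $\xi_\alpha$ to be $g_0$-orthonormal at $z$. Their norms in $\mathfrak h$ are then at most $C/r(z)$. Each $\xi_\alpha$ is the sum of a $G$-invariant field on $N$ and a linear field on the sphere. So at $z$ it satisfies the estimates defining $\cT^0$, and $\nabla\xi_\alpha$ satisfies those defining $\cT^1$. Consequently $Q^{\pm1}$ and $\cH$ satisfy at $z$ the estimates of $\cT^0$, while
$$Y_\alpha=\nabla^g\xi_\alpha=\nabla\xi_\alpha+g^{-1}*\nabla h*\xi_\alpha$$
satisfies those of $\cT^1$. This bounds $d\varphi$ and $A$. The expression \eqref{Omega} is quadratic in the $Y_\alpha$ and has no closed contraction, so $\Omega(g)\in\cT^2$.

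Every term of $D\Omega_g(u)$ retains at least one factor $Y_\alpha$, so $D\Omega_g(u)\in\cT^1$ for $u\in\cT^0$. For \eqref{DOmega}, the variation of $Y_\alpha$ has Euclidean norm at most $C(|\nabla u|+|u|)$, and it is composed with endomorphisms of total operator norm at most $C/r$. Every other term has operator norm at most $Cr^{-2}|u|$, hence Euclidean norm at most $C\sqrt n\,r^{-2}|u|$.
\end{proof}

\subsection{The model operator}

On stable symmetric $2$-tensors define
$$L_\infty=B-\cD,\qquad \cD=\frac{R^2}{d}\tr_\perp\nabla^2,\qquad Bu=-\tr_N(\nabla^N)^2u-2\cK_Nu-\frac2d(\tr_\perp u)\,g_S .$$
Since $k=(R^2+2)/d$, formulas \eqref{K} and \eqref{trace} give
\begin{equation}\label{LLinf}
(L-L_\infty)\,\cT^0\subset\cT^2 .
\end{equation}

The operator $B$ is algebraic, commutes with $\nabla^S$, and preserves the three blocks of a symmetric tensor on $N\times S_j$.
\begin{itemize}
\item On the $N$-block it is $\Delta_L-2$.
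\item On the mixed block it is the rough Laplacian on invariant $1$-forms of $N$. This is positive definite, because $\Ric_N>0$ excludes parallel $1$-forms.
\item On the sphere block it is $-2$ times a projection onto the multiples of $g_S$.
\end{itemize}
So $B$ is diagonalizable, with finitely many eigenvalues and bounded spectral projections, all independent of $k$. By (a), the eigenvalues are at least $-2$.

\begin{lem}\label{model}
For every invariant symmetric $e\in\cT^{3/2}$ there is an invariant symmetric $u\in R^{-3/2}\cT^0$ with $L_\infty u=e$.
\end{lem}

\begin{proof}
\emph{Step 1: the semigroup of $\cD$.} Given $x\in S_j$, let $x_0$ be a matrix supported in $d$ new columns with $x_0x_0^t=(R^2/d)I$. For $|\varepsilon|\le1$ put
$$(\Phi_\varepsilon T)(p,x)(v_1,\dots,v_q)=T\big(p,\ \varepsilon x+\sqrt{1-\varepsilon^2}\,x_0\big)(v_1,\dots,v_q).$$
The vectors $v_i\in T_{(p,x)}Z_j$ are tangent at the new point too. Matrices in the new columns with the same Gram matrix differ by a rotation of those columns. It follows that $\Phi_\varepsilon T$ is a well-defined stable tensor, that $\Phi_\varepsilon$ preserves $H$-invariance, and that $\Phi_\varepsilon\Phi_{\varepsilon'}=\Phi_{\varepsilon\varepsilon'}$. Also $\Phi_\varepsilon$ commutes with $B$.

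For $\varepsilon=\cos\theta$ the new point moves along a geodesic with initial velocity $x_0$, and the $v_i$ are parallel along it. The expression is even in $\theta$. By (P), its second derivative at $\theta=0$ is $(\nabla^2_{x_0,x_0}T)=\cD T$. Hence
$$\frac{d}{ds}\Phi_{e^{-s}}T=\cD\,\Phi_{e^{-s}}T .$$

\emph{Step 2: estimates.} Extend $e$ to nonzero matrices, using the radial projection of points and the tangential projection of vectors. The $i$-th derivatives of the tangential projection are $O(R^{-i})$, and $r\le CR$. So the estimates defining $\cT^a$ are equivalent to the same estimates for Euclidean derivatives of the extension along the sphere. At the point $\varepsilon x+\sqrt{1-\varepsilon^2}\,x_0$, the square of the weight is at least $c(r^2+(1-\varepsilon^2)R^2)$. The chain rule therefore gives
\begin{equation}\label{short}
\|(\nabla^S)^i\Phi_{e^{-s}}e\|\le C_i\,(sR^2)^{-3/4}\,r^{-i}\qquad(0<s\le1).
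\end{equation}
For $|\varepsilon|\le1/2$ the weight at that point is comparable to $R$, and the $\varepsilon$-derivatives of the point are $O(R)$. Taylor's formula then gives
\begin{equation}\label{long}
\Phi_\varepsilon e=e_0+\varepsilon e_1+\varepsilon^2e_2+\varepsilon^3\rho_\varepsilon,
\end{equation}
where $e_0,e_1,e_2,\rho_\varepsilon\in R^{-3/2}\cT^0$ uniformly in $\varepsilon$. The semigroup property implies $\Phi_\varepsilon e_i=\varepsilon^ie_i$, so $\cD e_i=-ie_i$.

\emph{Step 3: $e_i$ has no component in $\ker(B+i)$.} The $N$-block of $e_0$ is independent of $x$. It is thus a $G\times H$-invariant tensor on $N$, and (b) applies. The sphere block of $e_0$ has the form $v\mapsto\tr(\gamma vv^t)$, with $\gamma$ symmetric and commuting with $H$. As $W$ is irreducible, this is a multiple of $g_S$, on which $B=-2$. On the mixed block $B>0$. This settles $i=0$.

Invariance under $x\mapsto-x$ shows that the two unmixed blocks of $\Phi_\varepsilon e$ are even in $\varepsilon$. So $e_1$ is mixed, which settles $i=1$.

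By (a), the component of $e$ in $\ker(B+2)$ is a sum of terms $f\alpha$. Here $\alpha$ is $g_S$ or an $H$-invariant tensor on $N$, and $f$ is an invariant stable function. Write $f=F(xx^t)$, where $F$ is smooth on the positive definite matrices of trace $R^2$. With $s_0=(R^2/d)I$ we have
$$\Phi_\varepsilon f=F\big(s_0+\varepsilon^2(xx^t-s_0)\big).$$
The differential of $F$ at $s_0$ is an $H$-invariant linear form on traceless symmetric matrices. It vanishes by irreducibility, which settles $i=2$.

\emph{Step 4.} We may now define
$$u=\sum_{i=0}^2(B+i)^{-1}e_i+\int_0^\infty e^{-sB}\,\Phi_{e^{-s}}(e-e_0-e_1-e_2)\,ds .$$
The operator $e^{-sB}$ grows at most like $e^{2s}$. By \eqref{short} and \eqref{long}, the integral converges with all derivatives and $u\in R^{-3/2}\cT^0$. Applying $L_\infty$ to the integrand gives minus its $s$-derivative. Hence $L_\infty u=e$.
\end{proof}

\subsection{Iteration}

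\begin{lem}\label{lin}
Let $h\in R^{-3/2}\cT^0$ and $u\in\cT^0$ be invariant and symmetric. Then
$$D\cF_{g_0+h}(u)-L_\infty u\in R^{1/2}\cT^{3/2}.$$
\end{lem}

\begin{proof}
Put $g=g_0+h$. By Lemma \ref{lemOmega}, $D\Omega_g(u)\in\cT^1\subset R^{1/2}\cT^{3/2}$. In view of \eqref{LLinf}, it remains to treat the other terms of $D\cF_g(u)-Lu$. Each contains a factor in $R^{-3/2}\cT^0$, namely $h$, a derivative of $h$, or $g^{-1}-g_0^{-1}$. So it lies in $R^{-3/2}\cT^0\subset\cT^{3/2}$, unless it carries the factor $k$ of \eqref{trace}.

That factor arises in three ways. In the curvature terms it is accompanied by $R^{-2}$, which cancels it. In the terms coming from $g^{ab}\nabla_a\nabla_bg$, both derivatives are taken in a new column, by (P). In the terms coming from $\mathcal Q$, rule (P) shows that each differentiated factor has two arguments in a new column. If the direction of differentiation is not one of these two, then (C) applies.

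In the last two cases, therefore, both derivatives may be replaced by $\nabla^S$. The term then lies in $kR^{-3/2}\cT^2\subset R^{1/2}\cT^{3/2}$.
\end{proof}

\begin{prop}\label{approx}
There are invariant symmetric tensors $h_\nu\in R^{-3/2}\cT^0$, $\nu\ge1$, such that
$$\cF(g_0+h_\nu)\in R^{-\nu}\cT^{3/2},\qquad h_\nu-h_1\in R^{-5/2}\cT^0 .$$
\end{prop}

\begin{proof}
For $h_0=0$ we have $\cF(g_0)\in\cT^2\subset\cT^{3/2}$. Given $h_\nu$, Lemma \ref{model} provides $u\in R^{-\nu-3/2}\cT^0$ with $L_\infty u=-\cF(g_0+h_\nu)$. Put $h_{\nu+1}=h_\nu+u$. By Lemma \ref{lin}, whose estimates are uniform in $t$ below,
$$\cF(g_0+h_{\nu+1})=\int_0^1\big(D\cF_{g_0+h_\nu+tu}-L_\infty\big)u\,dt\ \in R^{-\nu-1}\cT^{3/2}.\qedhere$$
\end{proof}

\section{\textbf{Exact solutions}}

From now on we work on $Z$. Put
$$g_\nu=g_0+h_\nu,\qquad a=g_\nu^{-1},\qquad \cL=D\cF_{g_\nu},\qquad \omega=R^{3/4}/r .$$
Note that $\omega\ge cR^{-1/4}$. Since $h_\nu-h_1\in R^{-5/2}\cT^0$, \emph{all constants and exponents in this section are independent of $\nu$}, provided that $k$ exceeds a bound depending on $\nu$.

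\subsection{The estimate in $L^2$}

\begin{lem}\label{gap}
The operator $L$ on invariant symmetric $2$-tensors, and the operator $-\Delta-2$ on invariant functions, have no eigenvalue in $(-c,c)$.
\end{lem}

\begin{proof}
On $S_k$, the spherical harmonics of degree $i$ have eigenvalue $i+i^2/R^2$. Only even degrees contain $O(k)$-invariant functions. Those of degree two correspond to traceless symmetric endomorphisms of $W$, and none of them is $H$-invariant. This proves the assertion for functions, and hence for tensors $fg_S$.

On the $N$-block, $L$ acts in degree $i$ as $\Delta_L-2+i+i^2/R^2$. For $i=0$ we use (b). For $i=2$, condition (a) and the preceding paragraph show that $\ker\Delta_L$ does not contribute, so $L\ge c$. For $i\ge4$ we have $L\ge2$.

On the mixed block, $L$ is bounded below by the rough Laplacian on invariant $1$-forms of $N$, so $L\ge c$.

Finally, let $u$ be a traceless tensor in the sphere block. Extend it by zero in the normal direction to a function $\tilde u$ with values in the symmetric endomorphisms of $W\otimes\RR^k$. Then $|d\tilde u|^2=|\nabla u|^2+2R^{-2}|u|^2$, so $\int\langle Lu,u\rangle=\int|d\tilde u|^2$ by \eqref{K}. The mean of $\tilde u$ is symmetric, traceless and $H\times O(k)$-invariant, hence zero. The Poincar\'e inequality gives $\int|d\tilde u|^2\ge\int|u|^2$.
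\end{proof}

\begin{lem}\label{structure}
We have $\|a-g_0^{-1}\|\le CR^{-3/2}$ and $|\dv a|+|V(g_\nu)|\le C\omega$. Moreover,
$$\cL u=-\dv(a\nabla u)-2\cK u+\mathcal Ru,\qquad|\mathcal Ru|\le C\big(\omega|\nabla u|+\omega^2|u|\big).$$
\end{lem}

\begin{proof}
As in Lemma \ref{lin}, the factor $k$ in $\dv a$ and in $V$ comes with a derivative $\nabla^S$. So both are bounded by $C(R^{-3/2}+kR^{-3/2}r^{-1})\le C\omega$.

Rotate $x$ into the first $d$ columns and use an orthonormal frame adapted to the columns. By (P), $\nabla h_\nu$ has $O(k)$ nonzero components. The same holds for $\nabla^2h_\nu$, apart from $O(k^2)$ components with all four arguments in new columns. The latter are $O(R^{-3/2}r^{-2})$. Hence
$$|\nabla h_\nu|\le CR^{-1/2}\le C\omega,\qquad|\nabla^2h_\nu|\le C\big(R^{-1/2}+R^{1/2}r^{-2}\big)\le C\omega^2 .$$

Now differentiate \eqref{F}. A contraction between two tensors is bounded by the product of their Euclidean norms, and composition with $g_\nu^{\pm1}$ costs a constant factor. This handles the terms from $g^{ab}\nabla_a\nabla_bg$ and $\mathcal Q$. By \eqref{K}, the curvature terms together with $-2g$ contribute $-2\cK u+O(R^{-3/2}|u|)$. The term $D\Omega$ is covered by \eqref{DOmega}.
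\end{proof}

The next lemma expresses the drift away from the short orbits.

\begin{lem}\label{Hardy}
The function $\psi=\log\det(I+xx^t)$ satisfies $0\le\psi\le C\log R$, $|\nabla\psi|\le C/r$, and
$$\Delta\psi\ge kr^{-2}-C,\qquad \dv(a\nabla\psi)\ge kr^{-2}-C.$$
Consequently $\|\omega v\|_{L^2}\le CR^{-1/4}\|v\|_{H^1}$ for every tensor field $v$.
\end{lem}

\begin{proof}
Put $J=(I+xx^t)^{-1}$. The Euclidean derivatives of $\psi$ are
$$D\psi(v)=2\tr(Jvx^t),\qquad D^2\psi(v,v)=2\tr(Jvv^t)-\tr\big((J(vx^t+xv^t))^2\big).$$
The operator norms of $J^{1/2}$ and $J^{1/2}x$ are at most $1/r$ and $1$. On the sphere, $\nabla^2\psi=D^2\psi-R^{-2}D\psi(x)g_S$ and $0\le D\psi(x)\le2d$. Hence
$$|\nabla\psi|\le C/r,\qquad\|\nabla^2\psi\|\le Cr^{-2},\qquad\tr_\perp\nabla^2\psi\ge2r^{-2}-CR^{-2}.$$
By \eqref{trace}, $\Delta\psi\ge(2k-C)r^{-2}-C$. Replacing $\Delta$ by $\dv(a\nabla\cdot)$ changes this by at most $C(nR^{-3/2}+R^{3/4})r^{-2}=o(k)r^{-2}$.

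Multiply the inequality for $\Delta\psi$ by $|v|^2$ and integrate by parts:
$$k\int r^{-2}|v|^2\le C\int|v|^2+C\int r^{-1}|v||\nabla v| .$$
Thus $k\int r^{-2}|v|^2\le C\|v\|_{H^1}^2$, which is the last assertion.
\end{proof}

For an invariant symmetric tensor $u$, put $v=\operatorname{sign}(L)u$. Lemma \ref{gap} and the boundedness of $\cK$ give $\|v\|_{H^1}\le C\|u\|_{H^1}$ and $\int\langle Lu,v\rangle\ge c\|u\|_{H^1}^2$. By Lemmas \ref{structure} and \ref{Hardy},
$$\Big|\int\langle(\cL-L)u,v\rangle\Big|\le CR^{-1/4}\|u\|_{H^1}\|v\|_{H^1}.$$
We conclude that
\begin{equation}\label{L2}
\|u\|_{H^1}\le C\|\cL u\|_{L^2}.
\end{equation}

\subsection{The uniform estimate}

The region of short orbits has exponentially small volume. Nevertheless, the passage from $L^2$ to $L^\infty$ costs only a power of $R$.

\begin{prop}\label{sup}
There is $b$, independent of $k$ and $\nu$, such that $\sup|u|\le R^b\sup|\cL u|$ for all invariant symmetric $u$ of class $C^2$.
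\end{prop}

\begin{proof}
By \eqref{L2} we may assume $\sup|\cL u|=1$. Write $\mathcal P=\dv(a\nabla\cdot)$. Lemma \ref{structure} and Young's inequality give
$$\mathcal P|u|^2\ge-C(1+\omega^2)|u|^2-1 .$$
Put $\eta=R^{-1/4}$ and $w_0=e^{\eta\psi}|u|^2$. Then $1\le e^{\eta\psi}\le2$, and
$$\mathcal Pw_0=e^{\eta\psi}\mathcal P|u|^2+2\eta\,a(\nabla\psi,\nabla w_0)+\big(\eta\mathcal P\psi-\eta^2a(\nabla\psi,\nabla\psi)\big)w_0 .$$
For large $k$, the term $\eta kr^{-2}$ supplied by Lemma \ref{Hardy} dominates $C\omega^2=CR^{3/2}r^{-2}$. Hence $w=w_0+1$ satisfies
$$\mathcal Pw\ge-C|\nabla w|-Cw .$$
Testing with $w^{p-1}$, for $p\ge2$, gives $\int|\nabla w^{p/2}|^2\le Cp\int w^p$.

Since $\Ric=g_0$, the Sobolev inequality of Ilias \cite{Ili} holds on $Z$:
$$\|f\|_{L^{2\chi}}^2\le\|f\|_{L^2}^2+\frac{4(n-1)}{n(n-2)}\|\nabla f\|_{L^2}^2,\qquad\chi=\frac n{n-2}.$$
Thus $\|w\|_{L^{\chi p}}\le(1+Cp/n)^{1/p}\|w\|_{L^p}$. Moser's iteration with $p_i=2\chi^i$ yields
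$$\log\frac{\sup w}{\|w\|_{L^2}}\le\sum_i\frac1{p_i}\log\Big(1+\frac{Cp_i}n\Big).$$
There are at most $n\log n$ terms with $p_i\le n$, and each is at most $C/n$. The other terms sum to at most $Cn^{-1/2}\sum_{p_i>n}p_i^{-1/2}\le C$. So
$$\sup w\le n^C\|w\|_{L^2}\le n^C(\sup w)^{1/2}\|w\|_{L^1}^{1/2}.$$
Finally $\|w\|_{L^1}\le C$ by \eqref{L2}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Around each $z\in Z$ take a chart on a ball of fixed radius. It is the product of a normal chart of $N$ with the orthogonal projection of the sphere to its tangent space, followed by a linear map making $g_\nu(z)$ the identity matrix. Let $\|\cdot\|_{i+1/2}$ be the supremum of the $C^{i,1/2}$ norms of all components in all these charts.

The transition maps and the components of $g_0$, $g_\nu^{\pm1}$, $\xi_\alpha$ and $Q^{-1}$ have derivatives, up to the fixed order needed below, bounded by a fixed power of $R$. Every index sum has at most a fixed power of $n$ terms. We let $b$ denote varying exponents independent of $k$ and $\nu$.

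We first check that the Schauder constant is polynomial in the dimension (compare \cite{CD}). Differentiating the Gaussian kernel on $\RR^n$ gives
$$|\partial_i\partial_je^{t\Delta}f|\le Cn\,t^{-3/4}[f]_{1/2},\qquad|D\partial_i\partial_je^{t\Delta}f|\le Cn\,t^{-5/4}[f]_{1/2}.$$
For compactly supported $v$, write $\partial_i\partial_jv=-\int_0^\infty\partial_i\partial_je^{t\Delta}\Delta v\,dt$. To compare its values at $y$ and $y'$, split the integral at $t=|y-y'|^2$. This gives $[\partial_i\partial_jv]_{1/2}\le Cn[\Delta v]_{1/2}$.

The principal part of $\cL$ is the scalar operator $-g_\nu^{ij}\partial_i\partial_j$. We freeze its coefficients on balls whose radius is a sufficiently large negative power of $R$, cut off, and absorb the lower derivatives by interpolation along coordinate lines. The result is
$$\|u\|_{5/2}\le R^b\big(\|\cL u\|_{1/2}+\sup|u|\big).$$
With Proposition \ref{sup}, we get $\|u\|_{5/2}\le R^b\|\cL u\|_{1/2}$ for invariant $u$. The segment from $\cL$ to the self-adjoint operator $L$ consists of invariant elliptic operators. So $\cL$ has index zero on invariant tensors, and it is invertible with $\|\cL^{-1}\|\le R^b$.

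Write $\cF(g_\nu+u)=\cF(g_\nu)+\cL u+\mathcal N(u)$. By \eqref{F} and \eqref{Omega}, on the ball $\|u\|_{5/2}\le R^{-b}$ we have
$$\|\mathcal N(u)-\mathcal N(u')\|_{1/2}\le R^b\big(\|u\|_{5/2}+\|u'\|_{5/2}\big)\|u-u'\|_{5/2}.$$
Also $\|\cF(g_\nu)\|_{1/2}\le R^{b-\nu}$ by Proposition \ref{approx}. Now fix $\nu$ large compared with $b$, and then take $k$ large. The map $u\mapsto-\cL^{-1}(\cF(g_\nu)+\mathcal N(u))$ is a contraction of the ball of radius $2R^{2b-\nu}$. Its fixed point gives an invariant metric $g=g_\nu+u$ with
\begin{equation}\label{exact}
\cF(g)=0,\qquad|u|+|\nabla u|+|\nabla^2u|\le R^{-10}.
\end{equation}
By elliptic regularity, $g$ is smooth.

By Lemma \ref{soliton}, $(M,\check g)$ is a closed shrinking Ricci soliton. It remains to prove that it is Einstein. By Perelman's theorem \cite{Per}, closed solitons are gradient, so $\Ric(\check g)+\operatorname{Hess}f=\check g$ for some function $f$. This function is unique up to a constant, and is therefore preserved by all isometries. We choose the constant so that the standard soliton identity reads
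$$\Delta_{\check g}f-|df|_{\check g}^2+2f=0 .$$
The field $Y+\operatorname{grad}f$ is Killing, so it annihilates $f$. Hence $|df|_{\check g}\le|Y|_{\check g}$. By Lemmas \ref{lemOmega} and \ref{structure} and by \eqref{exact}, we have $|Y|_{\check g}\le C\omega$.

Lift $f$ to an invariant function on $Z$. Then
$$\Delta_{\check g}f=g^{ab}\nabla_a\nabla_bf-V(f)-g(\operatorname{grad}\varphi,\operatorname{grad}f),$$
and consequently
$$\big|\dv(g^{-1}\nabla f)+2f\big|\le C\omega|\nabla f| .$$
Test this against $\operatorname{sign}(-\Delta-2)f$, as in the proof of \eqref{L2}. Lemmas \ref{gap} and \ref{Hardy} give $\|f\|_{H^1}^2\le CR^{-1/4}\|f\|_{H^1}^2$. Thus $f=0$ for large $k$, and $\Ric(\check g)=\check g$. \hfill$\Box$

\section{\textbf{Spheres, sphere bundles and focal submanifolds}}

\subsection{Proof of Proposition \ref{inhom}}

Let $g$ be the metric in \eqref{exact}. The tensor $g-g_0$ and its first two derivatives are $O(R^{-3/2})$ in the norm $\|\cdot\|$. Hence $\|\Rm(g)-\Rm(g_0)\|\le CR^{-3/2}$. By O'Neill's formulas, $\Rm(\check g)$ differs from $\Rm(g)$ on horizontal vectors by terms quadratic in $A$, and $\|A\|\le C/r$.

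Let $z$ be a point with $xx^t=(R^2/d)I$, so that $r$ is comparable to $R$. At $z$, a unit vector tangent to $N$ has vertical part $O(1/R)$. So every sectional curvature of $N$ is approximated by one of $\check g$. Some sectional curvature of $N$ is positive, and the first assertion follows.

The horizontal vectors at $z$ that are tangent to the sphere form a subspace of codimension at most $\dim N$ in $T_{\pi(z)}M$. On this subspace,
\begin{equation}\label{null}
\|\Rm(\check g)(v,\cdot,\cdot,\cdot)\|\le CR^{-3/2}|v| .
\end{equation}

Suppose $\operatorname{rank}H\ge2$. The weight decomposition of $W$ provides $0\ne\xi\in\mathfrak h$ and a unit vector $w\in W$ with $\xi w=0$. Let $z'=(p,x)$, where $x$ has first column $Rw$ and all other columns zero. At $z'$ the field $\xi$ has length at most $C$.

Let $v$ be a unit matrix whose first column is zero and whose other columns lie in $(\ker\xi)^\perp\subset W$. The $H$-orbit of $z'$ lies in $Z_1$, so $v$ and $\xi v$ are horizontal by $O(k-1)$-invariance. Moreover,
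$$-g(A_v(\xi v),\xi)=g(\nabla^g_v\xi,\xi v)=|\xi v|^2+O(R^{-3/2})\ge c .$$
By O'Neill's formula, the plane spanned by $v$ and $\xi v$ has $\check g$-curvature at least $c$. The matrices $v$ considered here span a subspace of dimension at least $k-1>\dim N$, which meets every subspace of codimension at most $\dim N$. So no such subspace at $\pi(z')$ satisfies \eqref{null}. The curvature tensors at $\pi(z)$ and $\pi(z')$ are therefore not isometric. \hfill$\Box$

\subsection{Proof of Theorem \ref{bundles}}

Take $N=G$, with $g_N$ equal to $-\frac14$ times the Killing form, so that $\Ric=g_N$. Let $G$ act by left translations and $H$ by right translations. Let $\Cas$ be the Casimir operator of the Killing form, normalized to be the identity on $\mathfrak g$.

On left-invariant tensors, $\nabla_X=\frac12\operatorname{ad}_X$, so the rough Laplacian is $\Cas$. The formula $\Rm(X,Y)=-\frac14\operatorname{ad}_{[X,Y]}$ gives $2\cK_N=2-\Cas$ on $S^2\mathfrak g^*$. Thus
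$$\Delta_L=2\Cas\quad\text{on }S^2\mathfrak g^*.$$
This operator is nonnegative, and its kernel consists of the $\operatorname{Ad}G$-invariant forms. So (a) holds.

Condition (b) says that $\Cas$ does not have the eigenvalue $1$ on $H$-invariant forms. This is clear if $H=G$. In general, $\Cas=2$ on the tensor product of two distinct simple ideals. For simple $\mathfrak g$ with dual Coxeter number $h^\vee$, the decomposition of $S^2\mathfrak g$ (see \cite{LM}) gives the eigenvalues $0$ and $2+2/h^\vee$. The remaining ones are among the following.
$$\begin{array}{c|c}
\mathfrak g&\text{remaining eigenvalues}\\ \hline
\mathfrak{su}(2)&\text{none}\\
\mathfrak{su}(p),\ p\ge3&2-\frac2p,\quad1\\[2pt]
\mathfrak{so}(p),\ p\ge7&2-\frac4{p-2},\quad\frac p{p-2}\\[2pt]
\mathfrak{sp}(p),\ p\ge2&2-\frac1{p+1},\quad\frac p{p+1}\\[2pt]
\mathfrak g_2,\ \mathfrak f_4,\ \mathfrak e_6,\ \mathfrak e_7,\ \mathfrak e_8&\frac76,\ \frac{13}9,\ \frac32,\ \frac{14}9,\ \frac85\ \text{ respectively}
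\end{array}$$
The eigenvalue $1$ occurs only for $\mathfrak{su}(p)$ with $p\geq 3$, on a copy of the adjoint representation. Our assumption on $H$ thus gives (b), and Theorem \ref{main} applies.

For $H=G$ the quotient is the sphere $S^{dk-1}$. The round metric with Einstein constant $1$ has curvature $1/(dk-2)$. By Proposition \ref{inhom}, our metric is different from it. \hfill$\Box$

\begin{rem}
Let $W$ be an irreducible complex or quaternionic representation of $G$ with finite kernel. Take $N=G$ and $H=G\times U(1)$ or $H=G\times Sp(1)$, where the second factor acts trivially on $N$ and by scalars on $W$. The hypotheses of Theorem \ref{main} hold as above, and $\operatorname{rank}H\ge2$. So for large $k$, the complex or quaternionic projective space of $W\otimes_{\RR}\RR^k$ carries a $G\times O(k)$-invariant Einstein metric which is not locally homogeneous.
\end{rem}

\subsection{Proof of Theorem \ref{focal}}

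The fibre in \eqref{M2} is the unit sphere of the $+1$-eigenspace of $P_0$. This eigenspace is a module for the algebra $\mathcal C_{m-1}$ generated by $P_1P_2,\dots,P_1P_m$, and this algebra is spanned by $Spin(m)$. If $m\not\equiv0\pmod4$, there is only one irreducible module. If $m\equiv0\pmod4$ and the family is definite, only one of the two occurs. In either case the eigenspace is $W\otimes\RR^k$, with $W$ an irreducible representation of $Spin(m)$ of dimension $\delta(m)$.

For $m\ge5$ the group $Spin(m)$ is simple and has rank at least two, and $W$ has finite kernel. Moreover, $Spin(m)$ fixes no nonzero vector in $\mathfrak{so}(m+1)=\mathfrak{so}(m)\oplus\RR^m$. Theorem \ref{bundles} and Proposition \ref{inhom} now apply with $G=Spin(m+1)$ and $H=Spin(m)$. \hfill$\Box$

\end{document}
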